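\documentclass{article}
\usepackage{amsmath}
\begin{document}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\M{{\cal M}}
\def\Ham{{\rm Ham}}
\def\Symp{{\rm Symp}}
\def\aut{{\rm aut}}
\def\Hom{{\rm Hom}}
\def\eps{\varepsilon}

\begin{center}
{\bf On rational triviality of Hamiltonian fibrations over spheres}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

A smooth fibration whose fiber is a closed connected symplectic
manifold $(M,\omega)$ is called Hamiltonian if its structure group is
reduced to the group $\Ham(M)$ of Hamiltonian diffeomorphisms. Over
the sphere $S^{k+1}$, $k\geq 1$, such a fibration is glued from two
copies of $D^{k+1}\times M$ by a map $\varphi:S^k\to\Ham(M)$. We
denote its total space by $P_\varphi$.

If $M$ has the hard Lefschetz property, then an argument of Blanchard
shows that $P_\varphi$ has the same rational cohomology groups as
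$S^{k+1}\times M$ (\cite{Bl}). Using the action of $\pi_1(\Ham(M))$ on
quantum cohomology found by Seidel (\cite{Se}), Lalonde, McDuff, and
Polterovich removed the assumption on $M$, first for $k=1$
(\cite{LMP,McD1}). Lalonde and McDuff then did so for all $k$
(\cite{LM}). For $k=1$ the additive splitting is now known also over
the integers and for complex oriented cohomology theories
(\cite{AMS}).

The multiplication in cohomology may be twisted. This happens for the
fibration $\C P^3\to S^4$ and for fibrations obtained by moving the
center of a blow-up (\cite{Ke,McD2}). In these examples the fiber
contains holomorphic spheres. On the other hand, for $k=1$ McDuff
proved that the cohomology ring splits under vanishing assumptions on
the Gromov--Witten invariants of spheres in the fibers (\cite{McD1}).

The cohomology ring is only a part of the rational homotopy type. Let
$A(\cdot)$ be the algebra of rational polynomial forms and let
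$\rho:\M\to A(M)$ be the minimal model of $M$ (\cite{Su,FHT}). We call
$P_\varphi$ {\sl rationally trivial} if there is a homomorphism of
differential graded algebras $\M\to A(P_\varphi)$ whose restriction to
a fiber is homotopic to $\rho$. By the Leray--Hirsch theorem it gives
a quasi-isomorphism $A(S^{k+1})\otimes\M\to A(P_\varphi)$. Hence in
this case $P_\varphi$ has the same minimal model, and the same Massey
products, as $S^{k+1}\times M$. An example at the end of this note
shows that this is stronger than the splitting of the ring.

Whether a Hamiltonian fibration over a sphere can be rationally
nontrivial when its fiber has no holomorphic spheres has, as far as we
know, remained open, even for $k=1$ and $\omega|_{\pi_2(M)}=0$. We
show that it cannot, and we bound the area of a sphere which must
exist.

We write a smooth based map $\varphi$ as a family $g_{q,t}\in\Ham(M)$,
$(q,t)\in[0,1]^{k-1}\times[0,1]$, equal to the identity near the
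boundary of the cube. Let $K_t(x,q)$ be the Hamiltonian, of zero mean
over $M$, which generates the loop $t\mapsto g_{q,t}$. Put
$$
\ell(\varphi)=\int_0^1\Big(\max_{x,q}K_t-\min_{x,q}K_t\Big)\,dt .
$$
For $k=1$ this is the Hofer length of the loop.

\medskip
{\bf Theorem.}
{\sl Let $(M,\omega)$ be any closed connected symplectic manifold. If
$P_\varphi$ is not rationally trivial, then for every almost complex
structure $J$ compatible with $\omega$ there is a nonconstant
$J$-holomorphic sphere in $M$ of area at most $2\ell(\varphi)$.}
\medskip

Denote by $\aut(M)$ the space of homotopy self-equivalences of $M$.

\medskip
{\bf Corollary 1.}
{\sl Suppose that $M$ has no nonconstant $J$-holomorphic spheres for
some compatible $J$. Then every Hamiltonian fibration over a sphere
with fiber $M$ is rationally trivial. If $M$ is also simply connected,
then the homomorphism $\pi_k(\Symp(M))\to\pi_k(\aut(M))$ has finite
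image for every $k\geq 1$.

The assumption holds if $\omega|_{\pi_2(M)}=0$, if $M$ is a smooth
hypersurface of degree at least $2N-1$ in $\C P^N$, and if $M$ is a
minimal symplectic four-manifold which is neither rational nor ruled.}

\medskip
{\bf Corollary 2.}
{\sl For every closed simply connected symplectic manifold $M$, the
Hofer lengths of Hamiltonian loops which have infinite order in
$\pi_1(\aut(M))$ are bounded below by a positive constant.}
\medskip

We prove the theorem by comparing two maps into the free loop space.
The first lemma uses the action of the cohomology of the loop space on
Floer homology, which goes back to Floer and Viterbo (\cite{Fl,Vi}).
Loop spaces were applied to the related problem of Lagrangian
monodromy by Porcelli (\cite{Po}). Following Chekanov (\cite{Ch}), we
work below the energy at which spheres can bubble off. Therefore only
the classical transversality, compactness, and gluing theorems for
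Floer's equation are needed (\cite{FHS,HS,MS}).

\medskip
{\bf Lemma 1.}
{\sl Let $(X,\omega)$ be a closed connected symplectic manifold with a
compatible $J$, and let $g_t$ be a loop in $\Ham(X)$, based at the
identity, of Hofer length $\ell$. Suppose that there are no
nonconstant $J$-holomorphic spheres of area at most $2\ell$. Define
maps $\iota,\sigma:X\to LX$ into the free loop space by
$\iota(x)(t)=x$ and $\sigma(x)(t)=g_t(x)$. If $c\in H^r(LX;\Q)$,
$r>0$, and $\iota^*c=0$, then $\sigma^*c=0$.}
\medskip

{\sl Proof.} Let $\hbar\leq\infty$ be the least area of a nonconstant
$J$-holomorphic sphere. By Gromov compactness $\hbar>2\ell$. Let $K$
be the Hamiltonian of zero mean which generates $g_t$. Put
$$
a_+=\int_0^1\max K_t\,dt+\eta,\quad
a_-=-\int_0^1\min K_t\,dt+\eta,\quad a=a_++a_-=\ell+2\eta,
$$
and fix $\eta>0$ and $E$ so that $2a<E$ and $E+\eta<\hbar$.

Take a Morse--Smale function $f$ for the metric $\omega(\cdot,J\cdot)$
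and put
$$
H^0=\eps f,\qquad H^1_t=K_t+\eps f\circ g_t^{-1}.
$$
For small $\eps>0$ the 1-periodic orbits of these Hamiltonians are
nondegenerate. They are the loops $\iota(x)$ and $\sigma(x)$
respectively, where $x$ is a critical point of $f$. We consider finite
energy solutions $u:\R\times S^1\to X$ of the equation
\begin{equation}
\partial_su+J_{s,t}\,(\partial_tu-X_{H_{s,t}}(u))=0,\qquad
\omega(X_H,\cdot)=-dH.
\label{floer}
\end{equation}
We never perturb $J$. We make $H^1$ regular by a perturbation which
vanishes to second order along its orbits (\cite{FHS}, Theorem 5.1).
Equations depending on $s$ are also made regular by perturbing the
Hamiltonian. All perturbations are taken to tend to zero in $C^\infty$
together with $\eps$, and $o(1)$ refers to this limit.

Suppose that $u$ goes from the orbit $x(t)$ of $H^i$ to the orbit
$y(t)$ of $H^j$, and that these orbits correspond to critical points
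$x$ and $y$. Its weight is
$$
w(u)=\int u^*\omega+\int_0^1\big(H^i_t(x(t))-H^j_t(y(t))\big)\,dt
-\eps f(x)+\eps f(y).
$$
The weight is homotopy invariant and additive under gluing, and the
energy of $u$ equals
\begin{equation}
\int|\partial_su|^2=w(u)+\eps f(x)-\eps f(y)+\int(\partial_sH)(u).
\label{energy}
\end{equation}

{\sl a) Solutions of small energy.} Consider solutions $v$ of
(\ref{floer}) which converge to points at both ends. Let $J_{s,t}$
belong to a fixed family whose translates in $s$ are precompact in
$C^\infty_{loc}$, and let the Hamiltonians tend to zero with $\eps$.
We claim that there is $\delta>0$ such that, for small $\eps$, every
solution of energy less than $\delta$ has $\int v^*\omega=0$. If
$J_{s,t}\equiv J$, we claim that one can take $\delta=E+\eta$.

It suffices to show that all loops $v(s,\cdot)$ are shorter than the
injectivity radius, since then $v$ contracts to the path $v(s,0)$. If
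the first claim fails, there are solutions containing a long loop for
which both $\eps$ and the energy tend to zero. Translate the long loop
to $s=0$. There is no bubbling, so a subsequence converges locally
with all derivatives. The limit is a nonconstant holomorphic cylinder
of zero energy, which is impossible. In the second case bubbling is
excluded by $E+\eta<\hbar$. The limit then extends to a nonconstant
$J$-holomorphic sphere of area less than $\hbar$, which is again
impossible.

{\sl b) Two complexes.} Let $\Lambda$ be the ring of series
$\sum r_iT^{\lambda_i}$ with $r_i\in\Q$ and $0\leq\lambda_i\to\infty$.
Put $R=\Lambda/T^E\Lambda$. This is a local ring with residue field
$\Q$. Let $C^i$, $i=0,1$, be the $\Z/2$-graded free $R$-module on the
orbits of $H^i$. Its differential counts trajectories $u$ of $(H^i,J)$
of weight less than $E$ with the coefficients $\pm T^{w(u)}$. By
(\ref{energy}) their energy is less than $E+\eta$ for small $\eps$, so
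there is no bubbling. We now check that the weights are nonnegative
and describe the two complexes.

By a), the trajectories of $H^0$ of energy less than $E+\eta$ have
zero area, hence zero weight. For small $\eps$ such trajectories do
not depend on $t$ and are regular (\cite{HS}, \S 7; \cite{SZ}, \S 7).
Thus $C^0$ is the Morse complex of $f$ tensored with $R$.

For a trajectory $u$ of $H^1$ put $v(s,t)=g_t^{-1}(u(s,t))$, as in
\cite{Se}. This identifies the oriented moduli spaces for $(H^1,J)$
with those for $(F,g_t^*J)$, where $F_t=(H^1_t-K_t)\circ g_t$ is a
small perturbation of $\eps f$. The energy is preserved, so
$w(u)=\int v^*\omega$.

Fix, independently of $\eps$, homotopies of compatible structures from
$g_t^*J$ to $J$ and back, together with the usual deformations of
their composites to constant homotopies. Use Hamiltonians
interpolating between $F$ and $\eps f$. For all these equations the
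energy of a solution equals its area plus $o(1)$. By a), the area is
either zero or at least $\delta/2$. In particular $w(u)\geq 0$, and
the complex $\bar C^1=C^1\otimes_R\Q$ counts exactly the trajectories
$v$ of zero area.

Solutions of zero area of all these equations have energy $o(1)$.
Hence they do not bubble, and they break only into solutions of zero
area. Counting them, we obtain by the usual continuation argument a
homotopy equivalence between $\bar C^1$ and the Morse complex of $f$.
Therefore
\begin{equation}
H(\bar C^1)\cong H_*(X;\Q).
\label{local}
\end{equation}

{\sl c) Continuation with fixed $J$.} Now take $J_{s,t}\equiv J$ and
$H_s=H^0+\beta(s)(H^1-H^0)$, where $\beta$ increases from $0$ to $1$.
By (\ref{energy}), for small $\eps$ the energy of a solution is at
most $w(u)+a_+$. So this number is nonnegative, and there is no
bubbling while it is less than $E$. Counting solutions with the
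coefficients $\pm T^{w(u)+a_+}$ gives a chain map $\Phi:C^0\to C^1$.
The reverse homotopy and the coefficients $\pm T^{w(u)+a_-}$ give a
chain map $\Psi:C^1\to C^0$. If $\beta$ first increases from $0$ to a
value at most $1$ and then decreases to $0$, the energy is at most
$w(u)+a$. Deforming such functions $\beta$ to zero shows that
\begin{equation}
\Psi\Phi\ \mbox{ is chain homotopic to }\ T^a\cdot{\rm id}.
\label{inverse}
\end{equation}

{\sl d) The action of $c$.} Fix $\eps$ and all perturbations. Since
there is no bubbling, there is a common bound for the derivatives of
all loops $u(s,\cdot)$ and $t\mapsto g_t(v(s,t))$ on the solutions
used above, and of all loops $\sigma(x)$. For a loop $\gamma$ put
$$
e(\gamma)=(\gamma(1/m),\gamma(2/m),\dots,\gamma(1))\in X^m .
$$
For large $m$ there is a compact domain $Y\subset X^m$ with smooth
boundary which has the following two properties. First, $e$ sends all
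loops satisfying our bound into a compact part of the interior of $Y$.
Second, joining consecutive points by shortest geodesics defines a map
$\pi:Y\to LX$ such that $\pi e\iota$ is homotopic to $\iota$ and
$\pi e\sigma$ is homotopic to $\sigma$.

By Thom's theorem (\cite{Th}), after replacing $c$ by a nonzero
multiple, $\pi^*c$ is dual to a compact cooriented submanifold
$Z\subset Y$ of codimension $r$ with $\partial Z\subset\partial Y$. We
take $Z$ transverse to $e\iota$, to $e\sigma$, and to the evaluation
maps of all our moduli spaces. In particular it misses the images of
the periodic orbits.

Define $c_i:C^i\to C^i$ by counting parametrized trajectories with
$e(u(0,\cdot))\in Z$, with the coefficients $\pm T^{w(u)}$. This is
the usual cap product, with $m$ points on the circle $s=0$ in place of
one. The one-dimensional moduli spaces with this constraint have only
broken trajectories as ends, so $c_i$ is a chain map. For continuation
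solutions we consider pairs $(u,s_0)$ with $e(u(s_0,\cdot))\in Z$. The
additional ends $s_0\to\pm\infty$ show that, with the usual signs,
\begin{equation}
c_1\Phi\ \mbox{ is chain homotopic to }\ \Phi c_0 .
\label{commute}
\end{equation}

The map $c_0$ counts gradient lines through $(e\iota)^{-1}(Z)$. So it
induces the cap product with $\iota^*c=0$ on homology. Next apply the
argument for (\ref{commute}) to the zero area continuation solutions
$v$ of b), imposing the constraint on the loop
$t\mapsto g_t(v(s_0,t))$. It shows that under (\ref{local}) the
reduction of $c_1$ corresponds to counting gradient lines through
$(e\sigma)^{-1}(Z)$. That is, it induces the cap product with
$\sigma^*c$.

{\sl e) Comparison.} A finite free complex over a local ring is the
direct sum of a contractible complex and a complex whose differential
vanishes modulo the maximal ideal. Discard the contractible summands
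of $C^0$ and $C^1$. By b) and (\ref{local}), both complexes now have
rank $b=\dim H_*(X;\Q)$. On $C^0$ the differential and $c_0$ are zero.
Let $\partial$ be the differential of $C^1$. By (\ref{inverse}) and
(\ref{commute}) we have equalities of $b\times b$-matrices over $R$:
$$
\Psi\Phi=T^aI,\qquad \partial\Phi=0,\qquad c_1\Phi=\partial h
$$
for some $h$. Lift $\Phi$ and $\Psi$ to the domain $\Lambda$. Then
$\Psi\Phi=T^aU$, where $U\equiv I$ modulo $T^{E-a}$, so $U$ is
invertible. Since the matrices are square, it follows that
$\Phi U^{-1}\Psi=T^aI$. Multiply the second and third equalities by
$U^{-1}\Psi$ on the right. We get first
$\partial\equiv 0\pmod{T^{E-a}}$ and then
$c_1\equiv 0\pmod{T^{E-2a}}$. Since $E>2a$, the reduction of $c_1$ is
zero. By d), $\sigma^*c\cap[X]=0$, and so $\sigma^*c=0$. Lemma 1 is
proved.

\medskip
Let $\Omega$ be the differential $\M$-module of K\"ahler differentials
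of $\M$, with the universal derivation $D:\M\to\Omega$. Then
$\Hom_\M(\Omega,\M)$ is the complex of derivations of $\M$. Let
$\dim M=2n$. For simply connected $M$ the next lemma is the argument
by which F\'elix and Thomas embedded the rational homotopy groups of
$\aut(M)$ into the homology of $LM$ (\cite{FT}).

\medskip
{\bf Lemma 2.}
{\sl Let $\theta\in\Hom_\M(\Omega,\M)$ be a cocycle of degree $-k$. If
$[\theta(z)]=0$ in $H^{2n}(M;\Q)$ for every cocycle $z\in\Omega$ of
degree $2n+k$, then $\theta$ is a coboundary.}
\medskip

{\sl Proof.} By Poincar\'e duality the pairing $\int_M\rho(xy)$ gives
a quasi-isomorphism of $\M$-modules $\M\to\Hom_\Q(\M,\Q)$ of degree
$-2n$. The module $\Omega$ is semifree: it is free on the elements
$Dv$, where $v$ runs over the generators of $\M$, and $d(Dv)=D(dv)$
involves only earlier generators. Hence $\Hom_\M(\Omega,\cdot)$
preserves quasi-isomorphisms (\cite{FHT}, \S 6). We obtain a
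quasi-isomorphism $\Hom_\M(\Omega,\M)\to\Hom_\Q(\Omega,\Q)$. The
cohomology of its target is dual to $H(\Omega)$, and $\theta$ goes to
the functional $z\mapsto\int_M\rho\,\theta(z)$, which vanishes on
cocycles. Lemma 2 is proved.

\medskip
We now prove the theorem. Assume that $M$ has no nonconstant
$J$-holomorphic spheres of area at most $2\ell(\varphi)$.

We shall use the following remark. Let $B$ be a commutative
differential graded algebra and let $s$ be a closed element with
$s^2=0$. The homomorphisms $\M\to\Q[s]/(s^2)\otimes B$ are exactly the
maps
$$
v\mapsto\mu(v)+s\,\nu(Dv),
$$
where $\mu:\M\to B$ is a homomorphism and $\nu\in\Hom_\M(\Omega,B)$ is
a cocycle of degree $-\deg s$ for the module structure given by $\mu$.

Consider the map $\alpha:S^k\times M\to M$,
$\alpha(p,x)=\varphi(p)(x)$. Its source has the model
$\Q[s]/(s^2)\otimes\M$ with $\deg s=k$, and $\alpha$ is the identity
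over the base point of $S^k$. So $\alpha$ is represented by a
homomorphism
$$
v\mapsto v+s\,\theta(Dv),
$$
where $\theta\in\Hom_\M(\Omega,\M)$ is a cocycle of degree $-k$. We
claim that $\theta$ is a coboundary.

Fix a cocycle $z\in\Omega$ of degree $2n+k$. Let $\xi$ be a 1-form
generating $H^1(S^1)$. For any space $N$ and any map
$h:S^1\times N\to M$, the homomorphism $h^*\rho$ lifts to
$\Q[\xi]/(\xi^2)\otimes A(N)$ uniquely up to homotopy. Write the lift
as $\mu+\xi\,\nu D$ and put
$$
z(h)=[\nu(z)]\in H^{2n+k-1}(N;\Q).
$$
A homotopy between two lifts gives in the same way a cocycle in
$A(N)\otimes\Q[t,dt]$, whose values at $t=0$ and $t=1$ are
cohomologous. Hence $z(h)$ is well defined. It is natural in $N$, and
it vanishes if $h$ does not depend on the point of $S^1$. The
evaluation map $S^1\times LM\to M$ therefore gives a class
$c\in H^{2n+k-1}(LM;\Q)$ which vanishes on constant loops.

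Regard $q$ as a point of the torus $T^{k-1}$ and let
$h:S^1\times T^{k-1}\times M\to M$ be given by $h(t,q,x)=g_{q,t}(x)$.
This is the composition of $\alpha$ with a map
$S^1\times T^{k-1}\to S^k$ of degree $\pm 1$. The latter is
represented by $s\mapsto\pm\xi\tau$, where $\tau$ is the product of
the basic 1-forms of $T^{k-1}$. Therefore
\begin{equation}
z(h)=\pm[\tau]\times[\theta(z)]\in H^*(T^{k-1}\times M;\Q).
\label{sweep}
\end{equation}

Now take $X=M\times T^{k-1}\times T^{k-1}$ with the form
$\omega+\sum dq_i\wedge dp_i$ and with the product of $J$ and the
standard complex structure of the torus. Every holomorphic sphere in
$X$ lies in a copy of $M$. Consider $K_t(x,q)$ as a Hamiltonian on
$X$. Its flow is
$$
(x,q,p)\mapsto\Big(g_{q,t}(x),\ q,\
p+\int_0^t(\partial_qK_{t'})(g_{q,t'}(x),q)\,dt'\Big).
$$
The time-one map has the form $(x,q,p)\mapsto(x,q,p+\lambda(x,q))$.
Since it is symplectic, the form $\sum\lambda_i\,dq_i$ is closed, and
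so $\lambda$ does not depend on $x$. The mean of $\lambda$ over $M$ is
zero, because $\partial_qK_t$ has zero mean and $g_{q,t}$ preserves
the volume. Hence $\lambda=0$, and the flow is a loop in $\Ham(X)$ of
Hofer length $\ell(\varphi)$.

Apply Lemma 1 to this loop and to the pull-back of $c$ to $LX$. By
naturality, the class $\sigma^*c$ is the pull-back of $z(h)$ under the
projection $X\to T^{k-1}\times M$, which is injective on cohomology.
So $z(h)=0$, and $[\theta(z)]=0$ by (\ref{sweep}). Since $z$ was
arbitrary, Lemma 2 gives $\theta=d\chi$ for some
$\chi\in\Hom_\M(\Omega,\M)$, as claimed.

The cocycle $d(t\chi)$ with values in $\M\otimes\Q[t,dt]$ defines a
homotopy between $v\mapsto v$ and $v\mapsto v+s\,\theta(Dv)$. Pull
$\rho$ back to the two copies of $D^{k+1}\times M$ in $P_\varphi$ by
their projections onto $M$. We have shown that the restrictions of
these two homomorphisms to the common boundary are homotopic. The
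restriction $A(D^{k+1}\times M)\to A(S^k\times M)$ is surjective, so
one of them can be deformed until they agree on the boundary. This
gives a homomorphism from $\M$ to the fiber product of the two
algebras over $A(S^k\times M)$. By the Mayer--Vietoris theorem
$A(P_\varphi)$ maps quasi-isomorphically to this fiber product.
Lifting, we obtain a homomorphism $\M\to A(P_\varphi)$ whose
restriction to a fiber is homotopic to $\rho$. The theorem is proved.

\medskip
We turn to the corollaries. If $M$ is simply connected, then $\Ham(M)$
is the identity component of $\Symp(M)$. Moreover, the groups
$\pi_k(\aut(M))$, $k\geq 1$, are finitely generated, and
$\alpha\mapsto[\theta]$ identifies $\pi_k(\aut(M))\otimes\Q$ with the
cohomology of $\Hom_\M(\Omega,\M)$ in degree $-k$ (\cite{Su}, \S 11).
We have proved that $[\theta]=0$ whenever $2\ell(\varphi)$ is less
than the least area of a nonconstant $J$-holomorphic sphere. This
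gives Corollary 2 and the first part of Corollary 1.

It remains to check the three examples in Corollary 1. The case
$\omega|_{\pi_2(M)}=0$ is clear. Smooth hypersurfaces of a given
degree in $\C P^N$ are symplectomorphic to each other, and a very
general one of degree at least $2N-1$ contains no rational curves
(\cite{Cl}). In dimension four, for generic $J$ every simple
$J$-holomorphic sphere has $c_1\geq 1$. Smoothing its singularities
gives a connected embedded symplectic surface with $c_1\geq 1$. Either
this surface is an exceptional sphere or the manifold is a blow-up of
a rational or ruled one (\cite{MS2}). So in our case there are no
spheres for generic $J$.

\medskip
Finally we show that one exceptional sphere can destroy rational
triviality without changing the cohomology ring. As in \cite{BT}, a
Massey product is produced near the exceptional set of a blow-up.

Let $N$ be a closed simply connected symplectic four-manifold with
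$b_2\geq 3$. Take closed 2-forms $x,y,z$ whose classes are integral,
pairwise orthogonal, and of nonzero squares. Let $\gamma:S^3\to N$ be
the Whitehead product of spheres dual to $x$ and $y$. A small
fiberwise blow-up of $S^3\times N$ along the graph of $\gamma$ is a
Hamiltonian fibration $P\to S^3$ (\cite{Ke}). The even cohomology of
$P$ restricts isomorphically to the cohomology of the fiber, so the
ring $H^*(P;\Q)$ is that of a product.

Let $e$ be a Thom form of the exceptional set. Write $xy=d\zeta$ and
$yz=d\zeta'$ on $N$, and $y=d\kappa$ near the graph. Since 5-forms on
$N$ vanish, the Massey product $\langle x,y,e+z\rangle$ is represented
by
$$
\zeta(e+z)-x(\kappa e+\zeta')=(\zeta-x\kappa)\,e .
$$
The class $e+z/\!\int_Nz^2$ annihilates $[x]$ and $[e+z]$, hence the
whole indeterminacy. Its product with this representative has the
integral $\pm\int_{S^3}(\gamma^*\zeta-\gamma^*x\wedge\kappa)$. This is
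the Hopf invariant of $\gamma$ with respect to $x$ and $y$, which
equals $\pm\int_Nx^2\int_Ny^2\neq 0$. Thus $P$ is not formal. Its base
and fiber are formal, so it is not rationally trivial.

Our argument does not treat arbitrary bases, and it says nothing about
elements of finite order in $\pi_k(\aut(M))$.

\end{document}
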